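\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dv}{{\rm div}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\Sign}{{\rm Sign}}
\newcommand{\II}{{\rm II}}
\newcommand{\Lie}{\mathcal{L}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[]{Noncollapsed almost Einstein metrics on fake lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct infinitely many pairwise non-homeomorphic closed five-manifolds, all homotopy equivalent to one lens space, which carry metrics with Ricci curvature arbitrarily close to $4$ and with a common positive lower bound on the volume. As a consequence, two-sided Ricci curvature bounds, bounded diameter and noncollapsing do not imply finiteness of homeomorphism types even within a fixed homotopy type, and they do not bound the $\rho$-invariant. Five is the smallest dimension in which this can happen.
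\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $\mathcal{M}(n,v,D)$ be the class of closed Riemannian manifolds $(M^{n},g)$ satisfying
\begin{equation}\label{Class}
|\Ric_{g}|\leq n-1,\qquad \vol(M,g)\geq v>0,\qquad \diam(M,g)\leq D.
\end{equation}
We begin with the finiteness theorems related to this class. If the sectional curvature is bounded in place of the Ricci curvature, only finitely many diffeomorphism types occur, by Cheeger \cite{Che70}. If only a lower bound on the sectional curvature is kept, Grove and Petersen \cite{GP88} proved finiteness of homotopy types. Grove, Petersen and Wu \cite{GPW90} then passed from homotopy types to homeomorphism types for $n\geq4$. For the class (\ref{Class}) itself, Anderson and Cheeger \cite{AC91} proved finiteness of diffeomorphism types under an additional $L^{n/2}$ bound on the curvature, and Cheeger and Naber \cite{CN15} removed this assumption for $n=4$. A lower Ricci bound alone is not enough: Perelman \cite{Per97} constructed noncollapsed four-manifolds with positive Ricci curvature and unbounded second Betti number.

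In Perelman's examples the homotopy type varies. A finer problem is to decide what curvature bounds say about the manifolds in a single homotopy type. For sectional curvature, questions of this kind were raised by Yau and by Kapovitch, Petrunin and Tuschmann, and there are infinite families of counterexamples; see \cite{KPT05}, \cite{Ott11} and the recent preprint \cite{Geo26}. By \cite{GPW90}, those families must collapse. The noncollapsed counterpart for Ricci curvature is the following question.

\medskip
\noindent{\it Does a fixed homotopy type contain only finitely many homeomorphism types of manifolds in $\mathcal{M}(n,v,D)$?}
\medskip

\noindent The answer is yes for $n\leq4$ by \cite{CN15}. We know of no answer in the literature for any $n\geq5$. Our first main result gives a negative answer in dimension five, for metrics that are as close to being Einstein as one wishes. Let $L^{5}_{m}$ be the quotient of $S^{5}\subset\C^{3}$ by the $m$-th roots of unity.

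\begin{thm}\label{Main1}
Let $m\geq7$. There are infinitely many pairwise non-homeomorphic closed smooth five-manifolds, all homotopy equivalent to $L^{5}_{m}$, such that each of them admits, for every $\eta>0$, a metric $g$ with
\begin{equation}\label{Pinch}
\sup|\Ric_{g}-4g|_{g}\leq\eta,\qquad \Big|\vol(g)-\frac{\pi^{3}}{m^{2}}\Big|\leq\eta.
\end{equation}
\end{thm}

By Myers' theorem, for small $\eta$ a fixed rescaling puts all these metrics in one class $\mathcal{M}(5,v,D)$.

\begin{remark}
The dimension is optimal by \cite{CN15}. The fundamental group is needed as well, since homotopy equivalent simply connected closed five-manifolds are diffeomorphic \cite{Bar65}. The universal covers of our examples are all $S^{5}$.
\end{remark}

\begin{remark}
Our metrics are not Einstein, and the method does not produce Einstein metrics. We do not settle the corresponding question for Einstein five-manifolds.
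\end{remark}

The manifolds can be written down. Put $\xi=e^{2\pi i/m}$. For a positive integer $k\equiv1\pmod m$, consider the Brieskorn sphere
\begin{equation}\label{Brieskorn}
\Sigma_{k}=\{(x,y,u,w)\in S^{7}\subset\C^{4}\ |\ xy=u^{m}-w^{k}\},
\end{equation}
with the free action of $\Z_{m}$ generated by
\begin{equation}\label{Action}
\gamma(x,y,u,w)=(\xi x,\xi^{-1}y,\xi u,w).
\end{equation}
Quotients of Brieskorn spheres are a classical source of fake lens spaces \cite{Orl69}. Fake lens spaces can be told apart by the $\rho$-invariant of Atiyah and Singer \cite{AS68}, \cite{Wal99}, whose definition is recalled in \S7. Theorem \ref{Main1} follows from our second main result.

\begin{thm}\label{Main2}
Let $m\geq7$ and $k\equiv1\pmod m$. There is a closed smooth manifold $M_{k}$ with the following properties.
\begin{enumerate}
\item For every $\eta>0$, $M_{k}$ admits a metric which satisfies (\ref{Pinch}) and has constant curvature $1$ outside a set of volume at most $\eta$.
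\item $M_{k}$ is homeomorphic to $\Sigma_{k}/\Z_{m}$ and homotopy equivalent to $L^{5}_{m}$.
\item $|\rho(\gamma,\Sigma_{k})|\geq k$.
\end{enumerate}
\end{thm}

In particular, there is no bound for the $\rho$-invariant on $\mathcal{M}(5,v,D)$ when $v$ is small and $D$ is large. Taking products, we obtain the same conclusions in every dimension $4l+1\geq5$; see Corollary \ref{Products}.

The construction is a desingularization of the spherical orbifold $S^{5}/\Z_{m^{2}}$, whose singular set is a circle. Along this circle we insert a small copy of a Ricci-flat asymptotically locally Euclidean (ALE) rational homology ball. It is the quotient by $\Z_{m}$ of the Gibbons--Hawking space \cite{GH78} whose centers are the vertices of a regular $m$-gon; see \cite{Suv12}. As we go around the circle, the polygon is turned through the angle $2\pi k/m$. This leaves the homotopy type unchanged, but it makes the $\rho$-invariant grow linearly in $k$.

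The difficulty is that the turning produces Ricci curvature of order $k^{2}$, however small the inserted space is. One cannot remove this error by a correction that decays at infinity. The obstruction comes from the infinitesimal deformation $o$ which rescales the ALE space. It is of the type discovered by Biquard \cite{Biq13} for Einstein four-orbifolds and studied in general by Ozuch \cite{Ozu22}; see Deruelle and Ozuch \cite{DO24} for its effect on time-dependent families of ALE spaces. Ozuch showed that such obstructions do not prevent Ricci pinching in $L^{p}$ for $p<\infty$, and he asked about $L^{\infty}$ in a four-dimensional example \cite[\S7.3]{Ozu22}.

Our argument rests on the fact that $|o|$ decays exactly like $r^{-4}$, so that $o$ just fails to be integrable. The obstruction can therefore be cancelled by a tensor of size $1/\log R$ spread over the region $r\leq 2R$, provided this tensor is compatible with the Bianchi identity. Logarithmic devices of this sort are familiar from the failure of elliptic estimates in $L^{\infty}$. Here the cancellation makes the final error independent of $k$.

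We study the ALE space in \S\S2--4, construct the metrics in \S\S5--6, and determine the topology in \S7.

\section{Gibbons--Hawking spaces with dihedral symmetry}

\noindent In this section, we describe the ALE space and its symmetries. The integer $m\geq7$ is fixed from now on.

Write points of $\R^{3}=\C\times\R$ as $p=(p_{1}+ip_{2},p_{3})$, and set
$$q_{j}=(\xi^{j},0),\qquad V_{j}=\frac{1}{2|p-q_{j}|},\qquad V=\sum_{j=0}^{m-1}V_{j}.$$
The Gibbons--Hawking space $X$ is a smooth four-manifold with a circle action whose orbit space is $\R^{3}$. The action is free except for one fixed point over each $q_{j}$. Away from these points there is a connection form $\theta$ with $d\theta=*dV$, and
\begin{equation}\label{GH}
g=V^{-1}\theta^{2}+V|dp|^{2}
\end{equation}
extends to a complete hyperk\"ahler metric on $X$. Its K\"ahler forms are
$$\omega_{a}=\theta\wedge dp_{a}-V*dp_{a},\qquad a=1,2,3.$$
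We orient $X$ so that they are self-dual. The forms $\bar{\omega}_{a}=\theta\wedge dp_{a}+V*dp_{a}$ are then anti-self-dual.

With $V_{0}=m/(2|p|)$ in place of $V$, formula (\ref{GH}) gives the flat cone $g_{0}=dr^{2}+r^{2}g_{L}$ over $L=S^{3}/\langle\diag(\xi,\xi^{-1})\rangle$. In coordinates $(\zeta_{1},\zeta_{2})\in\C^{2}$,
\begin{equation}\label{Moment}
mp=\Big(\zeta_{1}\zeta_{2},\ \frac{|\zeta_{1}|^{2}-|\zeta_{2}|^{2}}{2}\Big),\qquad r^{2}=2m|p|.
\end{equation}
The circle acts by $\diag(e^{is/m},e^{-is/m})$, and we orient $\R^{3}$ so that its connection form $\theta_{0}$ satisfies $d\theta_{0}=*dV_{0}$.

Let $D_{m}\subset SO(3)$ be the dihedral group of order $2m$ preserving the polygon $\{q_{j}\}$. Since $\sum q_{j}=0$, we have $V-V_{0}=O(|p|^{-3})$. Integrating along rays from infinity, we obtain a $D_{m}$-invariant primitive $\vartheta=O(|p|^{-3})$ of $*d(V-V_{0})$ on $\{|p|>2\}$. This region is simply connected. So we can identify the two circle bundles over it in such a way that $\theta=\theta_{0}+\vartheta$. Then
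\begin{equation}\label{ALE}
g-g_{0}=O(r^{-4}).
\end{equation}
Here and below, $T=O(r^{\delta})$ means that $|\nabla^{i}T|\leq C_{i}r^{\delta-i}$ for all $i$.

Let $G$ be the group of circle-equivariant maps of $X$ which preserve $\theta$ and cover an element of $D_{m}$. It is an extension of $D_{m}$ by the circle, and it acts by isometries of $g$. On the end it also preserves $\theta_{0}$ and $g_{0}$. There it is generated by the abelian group $G_{0}$ of classes of unitary matrices $\diag(\lambda_{1},\lambda_{2})$ with $(\lambda_{1}\lambda_{2})^{m}=1$, together with the involution
$$\iota(\zeta_{1},\zeta_{2})=(\bar{\zeta}_{2},\bar{\zeta}_{1}).$$
We extend $r$ to a smooth $G$-invariant function $r\geq1$ on $X$. We also fix a $G$-invariant cutoff function $\chi$, supported in the end and equal to $1$ for large $r$.

\begin{lem}\label{Free}
The element $\gamma=\diag(e^{2\pi i/m^{2}},e^{2\pi i(m-1)/m^{2}})$ of $G_{0}$ generates a free action of $\Z_{m}$ on $L$ and on $X$.
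\end{lem}
\begin{proof}
The matrix generates a group of order $m^{2}$ acting freely on $S^{3}$, and its $m$-th power is $\diag(\xi,\xi^{-1})$. This proves the assertion for $L$. A nontrivial power of $\gamma$ covers a nontrivial rotation about the $p_{3}$-axis, so its fixed points in $X$ lie over this axis. The axis contains no $q_{j}$, and the map preserves $\theta$. Hence it turns all the fibers over the axis through the same angle. This angle is nonzero, as we see on the end.
\end{proof}

\section{Weighted H\"older spaces and the kernel of the Lichnerowicz operator}

\noindent In this section, we collect the linear theory on $X$ and compute the $G$-invariant part of the kernel.

Let $\delta^{*}$ be the symmetrized covariant derivative and let $\beta h=-\dv\,h+\frac{1}{2}d\,\tr\,h$ be the Bianchi operator. Let $P=\nabla^{*}\nabla-2\mathring{R}$ be the Lichnerowicz operator on symmetric $2$-tensors, and let $\Ric'$ be the linearization of the Ricci tensor at $g$. Since $g$ is Ricci-flat, we have (see \cite{Bes87})
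\begin{equation}\label{Identities}
\Ric'=\tfrac{1}{2}P-\delta^{*}\beta,\qquad \beta\,\Ric'=0,\qquad 2\beta\delta^{*}=\nabla^{*}\nabla,\qquad \beta P=\nabla^{*}\nabla\beta.
\end{equation}

Fix $0<\alpha<1$, and let $C^{l,\alpha}_{\delta}$ be the usual weighted H\"older space of tensors bounded by a multiple of $r^{\delta}$. We use the following standard facts \cite{LM85}, \cite{Bar86}, which hold for $-2<\delta<0$.
\begin{itemize}
\item[(a)] On functions and on $1$-forms, $\nabla^{*}\nabla:C^{2,\alpha}_{\delta}\rightarrow C^{0,\alpha}_{\delta-2}$ is an isomorphism.
\item[(b)] The operator $P:C^{2,\alpha}_{\delta}\rightarrow C^{0,\alpha}_{\delta-2}$ is Fredholm. Its kernel $\mathcal{K}$ is independent of $\delta$, and its range is the annihilator of $\mathcal{K}$ for the $L^{2}$ pairing. In Euclidean coordinates on the cover of the end, an element of $\mathcal{K}$ has the form $cr^{-2}+O(r^{-5/2})$ with $c$ constant.
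\item[(c)] In both cases, if the right hand side is $O(r^{\delta-2})$, then the solution is $O(r^{\delta})$.
\end{itemize}

On the flat cone, let $J_{a}$ be the complex structure of $\omega_{a}$, and let $s_{a}$ be the unit $1$-form dual to $J_{a}\partial_{r}$. The tensors $s_{3}^{2}$ and $s_{1}^{2}+s_{2}^{2}$ are $G$-invariant.

\begin{prop}\label{Kernel}
The $G$-invariant part of $\mathcal{K}$ is spanned by one tensor $o$, and
\begin{equation}\label{Leading}
o=4m^{2}r^{-4}(dr^{2}-s_{3}^{2})+O(r^{-6}).
\end{equation}
\end{prop}
\begin{proof}
The trace of an element of $\mathcal{K}$ is a decaying harmonic function, so it vanishes. A traceless symmetric tensor can be written uniquely as $\sum_{a}\omega_{a}\circ\Omega^{a}$, where the $\Omega^{a}$ are anti-self-dual $2$-forms and $\circ$ denotes composition of endomorphisms. On a hyperk\"ahler four-manifold, $P$ acts on each $\Omega^{a}$ as the Hodge Laplacian; see \cite{Biq13}. For an element of $\mathcal{K}$, integration by parts therefore shows that $\Omega^{a}$ is closed. Its leading term $cr^{-2}$ is then closed too, which forces $c=0$. Thus $\Omega^{a}\in L^{2}$.

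The space of $L^{2}$ harmonic $2$-forms on $X$ has dimension $m-1$. It is spanned by
$$\Omega_{j}=\sum_{b=1}^{3}\partial_{b}\Big(\frac{V_{j}}{V}\Big)\bar{\omega}_{b},\qquad 0\leq j\leq m-1,$$
with the single relation $\sum_{j}\Omega_{j}=0$; see \cite{Rub86}, \cite{HHM04}. Hence the map
$$(v_{j})\mapsto\sum_{a,j}v_{j}^{a}\,\omega_{a}\circ\Omega_{j}$$
identifies $\mathcal{K}$ with the space of vector fields on the set $\{q_{j}\}$ modulo constant ones. The group $G$ acts through the natural action of $D_{m}$. The stabilizer of $q_{j}$ contains the half-turn about the line through $q_{j}$. So the invariant fields are the multiples of $v_{j}=q_{j}$, and we let $o$ correspond to this field.

We have $o=\sum_{a,b}(\partial_{b}f_{a})\,\omega_{a}\circ\bar{\omega}_{b}$, where $f_{a}=\sum_{j}q_{j}^{a}V_{j}/V$. Here $f_{3}=0$, and
$$\frac{V_{j}}{V}=\frac{1}{m}\Big(1+\frac{q_{j}\cdot p}{|p|^{2}}\Big)+O(|p|^{-2}).$$
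Since $\sum_{j}q_{j}^{a}q_{j}^{b}=\frac{m}{2}\delta_{ab}$ for $a,b\leq2$, we get $f_{a}=p_{a}/(2|p|^{2})+O(|p|^{-2})$ for $a=1,2$. Therefore
$$o=\frac{1}{2|p|^{2}}\sum_{a=1}^{2}\omega_{a}\circ\hat{\omega}_{a}+O(r^{-6}),\qquad \hat{\omega}_{a}=\sum_{b}\Big(\delta_{ab}-\frac{2p_{a}p_{b}}{|p|^{2}}\Big)\bar{\omega}_{b},$$
where the leading term may be computed on the flat cone. There, $\hat{\omega}_{a}$ is the image of $\omega_{a}$ under the reflection in the hyperplane orthogonal to $\partial_{r}$. As an endomorphism, it equals $-J_{a}$ on the span of $\partial_{r}$ and $J_{a}\partial_{r}$, and it equals $J_{a}$ on the orthogonal complement. Thus
$$\omega_{a}\circ\hat{\omega}_{a}=dr^{2}+s_{a}^{2}-s_{b}^{2}-s_{c}^{2},\qquad\{a,b,c\}=\{1,2,3\}.$$
The sum for $a=1,2$ is $2(dr^{2}-s_{3}^{2})$, and (\ref{Leading}) follows from (\ref{Moment}).
\end{proof}

\section{The linearized Ricci equation on the ALE space}

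\noindent In this section, we solve the linearized Ricci equation up to an arbitrarily small uniform error, without any orthogonality condition.

\begin{prop}\label{Approx}
Let $F=O(r^{-5/2})$ be a $G$-invariant symmetric $2$-tensor on $X$ with $\beta F=0$. For every $\eta>0$ there is a $G$-invariant symmetric $2$-tensor $h=O(r^{-1/2})$ such that
$$\sup_{X}|\Ric'(h)-F|\leq\eta.$$
\end{prop}
\begin{proof}
On the cone, consider the $G$-invariant tensor
$$K=2s_{3}^{2}-s_{1}^{2}-s_{2}^{2}.$$
It has constant norm and no radial component. Its restriction to $L$ is trace-free. This restriction is also divergence-free, since on $S^{3}$ each $s_{a}$ is dual to a unit Killing field. It follows that $\psi(r)K$ is trace-free and divergence-free for $g_{0}$, for every function $\psi$.

Fix a large $r_{0}$. For $R>2r_{0}$, choose a function $\psi_{R}$ with values in $[0,1]$, supported in $[r_{0},2R]$ and equal to $1$ on $[2r_{0},R]$, such that $|\psi_{R}^{(i)}|\leq C_{i}r^{-i}$ uniformly in $R$. Put $E_{R}=\psi_{R}(r)K$. By (\ref{ALE}), $\beta E_{R}=O(r^{-5})$ uniformly in $R$. In particular,
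\begin{equation}\label{EBounds}
\sup|E_{R}|+\|\beta E_{R}\|_{C^{0,\alpha}_{-7/2}}\leq C,
\end{equation}
where $C$ is independent of $R$. By (\ref{Leading}), $\langle K,o\rangle=-8m^{2}r^{-4}+O(r^{-6})$. Hence
$$\int_{X}\langle E_{R},o\rangle\,d\vol_{g}=-8m^{2}\vol(L)\log R+O(1).$$
The function $\langle F,o\rangle$ is integrable. Thus
$$\lambda_{R}=\frac{\int_{X}\langle F,o\rangle\,d\vol_{g}}{\int_{X}\langle E_{R},o\rangle\,d\vol_{g}}\rightarrow0\qquad\text{as } R\rightarrow\infty.$$

The tensor $F-\lambda_{R}E_{R}$ is $G$-invariant and orthogonal to $o$. By Proposition \ref{Kernel}, it is orthogonal to all of $\mathcal{K}$. By (b) and (c) with $\delta=-1/2$, there is $h=O(r^{-1/2})$ with
$$\tfrac{1}{2}Ph=F-\lambda_{R}E_{R}.$$
After averaging, $h$ is $G$-invariant. The constants in the bound for $h$ depend on $R$, but this will not matter.

The $1$-form $W=\beta h$ is $O(r^{-3/2})$. By (\ref{Identities}) and $\beta F=0$,
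$$\nabla^{*}\nabla W=-2\lambda_{R}\,\beta E_{R}.$$
So (a) with $\delta=-3/2$ and (\ref{EBounds}) give $\sup|\nabla W|\leq C|\lambda_{R}|$, with $C$ independent of $R$. Finally,
$$\Ric'(h)-F=-\lambda_{R}E_{R}-\delta^{*}W.$$
The right hand side is bounded by $C|\lambda_{R}|$, which is at most $\eta$ for large $R$.
\end{proof}

\section{Almost Einstein metrics on a twisted tube}

\noindent In this section, we construct the metric near the singular circle. Fix $k$ and $\eta>0$, and put $\kappa=k/(2m)$. All constants may depend on $k$ and $\eta$, but not on the small parameter $\epsilon$ introduced below.

Given a positive function $A$, a metric $\mathbf{g}$ and a vector field $Y$ on a domain in $X$, we define the $z$-independent metric
\begin{equation}\label{Stationary}
\mathcal{G}(A,\mathbf{g},Y)=A^{2}dz^{2}+\mathbf{g}_{ij}(dx^{i}+\kappa Y^{i}dz)(dx^{j}+\kappa Y^{j}dz)
\end{equation}
on the product of this domain with $\R$. The slices $z={\rm const}$ have unit normal $\nu=A^{-1}(\partial_{z}-\kappa Y)$. With $\mathcal{D}=-\kappa A^{-1}\Lie_{Y}$, their second fundamental form is $\II=\frac{1}{2}\mathcal{D}\mathbf{g}$. The Gauss, Codazzi and Riccati equations give
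\begin{equation}\label{ADM}
\begin{aligned}
\Ric(\nu,\nu)&=-\mathcal{D}(\tr\,\II)-|\II|^{2}-A^{-1}\Delta A,\\
\Ric(\nu,\cdot)|_{TX}&=\dv\,\II-d\,\tr\,\II,\\
\Ric|_{TX}&=\Ric_{\mathbf{g}}-\mathcal{D}\II+2\,\II^{2}-(\tr\,\II)\,\II-A^{-1}\nabla^{2}A.
\end{aligned}
\end{equation}
All operations on the right refer to $\mathbf{g}$, and $\Delta=\tr\nabla^{2}$.

We choose $Y$, $A$ and $\mathbf{g}$ in turn. Let $Y_{0}$ be the Killing field of the cone which generates the rotations $R_{s}(\zeta)=e^{is}\zeta$. It is $G_{0}$-invariant, and $\iota$ reverses it. Since $Y_{0}$ is linear, $\nabla^{*}\nabla(\chi Y_{0})=O(r^{-5})$. By (a) and (c), there is a unique vector field
\begin{equation}\label{Y}
Y=\chi Y_{0}+O(r^{-3/2})\qquad\text{with}\qquad\nabla^{*}\nabla Y=0.
\end{equation}
By uniqueness it has the same symmetries as $Y_{0}$. Put
$$S=\tfrac{1}{2}\Lie_{Y}g=O(r^{-5/2}).$$
The function $\tr\,S=\dv\,Y$ is harmonic and decays, and $\beta S=0$ by (\ref{Identities}). Hence
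\begin{equation}\label{TT}
\tr\,S=0,\qquad\dv\,S=0.
\end{equation}

Next, $\Delta(\chi r^{2}/2)=4+O(r^{-4})$. So there is a unique function
\begin{equation}\label{Phi}
\phi=\tfrac{1}{2}\chi r^{2}+O(r^{-3/2})\qquad\text{with}\qquad\Delta\phi=4+\kappa^{2}|S|^{2}.
\end{equation}
Define
\begin{equation}\label{F}
F=4g-\nabla^{2}\phi+\kappa^{2}T,\qquad T=\Lie_{Y}S-2S^{2}.
\end{equation}
Both $Y$ and $S$ change sign under $\iota$. Therefore $\phi$, $T$ and $F$ are $G$-invariant.

\begin{lem}\label{Bianchi}
$\beta F=0$.
\end{lem}
\begin{proof}
We take Lie derivatives of the identities (\ref{TT}) along $Y$, using $\Lie_{Y}g=2S$. The first identity gives $\tr(\Lie_{Y}S)=2|S|^{2}$, that is, $\tr\,T=0$.

The variation of the Christoffel symbols is $\dot{\Gamma}^{l}_{ij}=\nabla_{i}S^{l}_{j}+\nabla_{j}S^{l}_{i}-\nabla^{l}S_{ij}$. By (\ref{TT}), $g^{ij}\dot{\Gamma}^{l}_{ij}=0$. Also $S^{i}_{l}\dot{\Gamma}^{l}_{ij}=\frac{1}{2}\nabla_{j}|S|^{2}$. So the second identity gives
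$$\dv(\Lie_{Y}S)_{j}=2S^{il}\nabla_{i}S_{lj}+\tfrac{1}{2}\nabla_{j}|S|^{2}=2\,\dv(S^{2})_{j}+\tfrac{1}{2}\nabla_{j}|S|^{2}.$$
Thus $\beta T=-\frac{1}{2}d|S|^{2}$. On the other hand, $g$ is Ricci-flat, so
$$\beta(\nabla^{2}\phi)=-\tfrac{1}{2}d\Delta\phi=-\tfrac{1}{2}\kappa^{2}d|S|^{2}.$$
The two contributions to $\beta F$ cancel.
\end{proof}

Let $H=-\frac{1}{3}r^{4}g_{L}$. The metric of constant curvature $\epsilon^{2}$ near the tip of the cone is
\begin{equation}\label{Outer}
g^{\rm out}_{\epsilon}=dr^{2}+\epsilon^{-2}\sin^{2}(\epsilon r)g_{L}=g_{0}+\epsilon^{2}H+O(\epsilon^{4}r^{4}).
\end{equation}
So the linearized Ricci operator of $g_{0}$ sends $H$ to $3g_{0}$. By (\ref{ALE}), $\Ric'(\chi H)=3g+O(r^{-4})$. By (\ref{Y}), (\ref{Phi}) and (\ref{F}), $F=3g+O(r^{-5/2})$. In view of Lemma \ref{Bianchi} and (\ref{Identities}), Proposition \ref{Approx} applies to $F-\Ric'(\chi H)$. We obtain a $G$-invariant tensor
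\begin{equation}\label{h}
h=\chi H+O(r^{-1/2})\qquad\text{with}\qquad\sup_{X}|\Ric'(h)-F|\leq\frac{\eta}{2}.
\end{equation}
We now fix $h$ and set
$$A_{\epsilon}=1-\epsilon^{2}\phi,\qquad g_{\epsilon}=g+\epsilon^{2}h,\qquad\mathcal{G}^{\rm in}=\mathcal{G}(A_{\epsilon},\epsilon^{2}g_{\epsilon},Y).$$

\begin{prop}\label{Tube}
For small $\epsilon$, $\mathcal{G}^{\rm in}$ is a Riemannian metric on $\R\times\{r\leq2\epsilon^{-1/2}\}$, and there
$$|\Ric_{\mathcal{G}^{\rm in}}-4\mathcal{G}^{\rm in}|_{\mathcal{G}^{\rm in}}\leq\frac{\eta}{2}+C\epsilon^{1/2}.$$
\end{prop}
\begin{proof}
We have $h=O(r^{2})$, $\phi=O(r^{2})$ and $Y=O(r)$, while $\epsilon^{2}r^{2}\leq4\epsilon$ in this region. So $\mathcal{G}^{\rm in}$ is a metric. With norms and derivatives taken with respect to $g$,
$$\epsilon^{-2}\,\II=-\kappa S+O(\epsilon^{2}r^{2}),\qquad\epsilon^{-2}\Ric_{g_{\epsilon}}=\Ric'(h)+O(\epsilon^{2}r^{2}).$$
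Substituting into (\ref{ADM}) and using (\ref{TT}), we find
\begin{align*}
\Ric(\nu,\nu)&=-\kappa^{2}|S|^{2}+\Delta\phi+O(\epsilon^{2}r^{2}),\\
\epsilon^{-1}\Ric(\nu,\cdot)|_{TX}&=O(\epsilon r),\\
\epsilon^{-2}\Ric|_{TX}&=\Ric'(h)-\kappa^{2}T+\nabla^{2}\phi+O(\epsilon^{2}r^{2}).
\end{align*}
The powers of $\epsilon$ on the left convert $g$-norms into $\mathcal{G}^{\rm in}$-norms, up to a factor $1+O(\epsilon)$. By (\ref{Phi}), the first line is $4+O(\epsilon)$. The second line is $O(\epsilon^{1/2})$. By (\ref{F}), the third line is $4g+(\Ric'(h)-F)+O(\epsilon)$. The proposition now follows from (\ref{h}).
\end{proof}

\section{Almost Einstein metrics on closed manifolds}

\noindent In this section, we define $M_{k}$ and prove part (1) of Theorem \ref{Main2}.

Let $Q$ be the quotient of $S^{5}\subset\C\times\C^{2}$ by the group generated by $\diag(1,\xi,\xi^{-1})$. Away from its singular circle $\{t=0\}$, the round metric of $Q$ is
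$$\cos^{2}t\,dz^{2}+dt^{2}+\sin^{2}t\,g_{L},\qquad z\in\R/2\pi\Z,\quad0<t\leq\frac{\pi}{2}.$$

The rotation $\tau=R_{2\pi\kappa}=\diag(e^{\pi ik/m},e^{\pi ik/m})$ belongs to $G_{0}$, so it acts on all of $X$. Form the mapping torus
$$N_{k}=(\R\times X)/\sim,\qquad(z,x)\sim(z+2\pi,\tau^{-1}x).$$
On the end of $X$ write $x=(r,\sigma)$ with $\sigma\in L$. The formula
\begin{equation}\label{Gluing}
(z,r,\sigma)\mapsto(z,\ t=\epsilon r,\ R_{\kappa z}\sigma)
\end{equation}
defines a diffeomorphism from $\{\epsilon^{-1/2}<r<3\epsilon^{-1/2}\}\subset N_{k}$ onto the region $\{\epsilon^{1/2}<t<3\epsilon^{1/2}\}$ of $Q$. We use it to glue $\{r<3\epsilon^{-1/2}\}\subset N_{k}$ to $\{t>\epsilon^{1/2}\}\subset Q$. The result is a closed manifold $\widetilde{M}_{k}$, whose diffeomorphism type does not depend on the small number $\epsilon$.

The abelian group $G_{0}$ acts on both pieces, and it commutes with (\ref{Gluing}). By Lemma \ref{Free}, its subgroup $\Z_{m}=\langle\gamma\rangle$ acts freely on $\widetilde{M}_{k}$. We define
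$$M_{k}=\widetilde{M}_{k}/\Z_{m}.$$

\begin{proof}[Proof of Theorem \ref{Main2} (1)]
The pullback of the round metric by (\ref{Gluing}) is
$$\mathcal{G}^{\rm out}=\mathcal{G}(\cos(\epsilon r),\epsilon^{2}g^{\rm out}_{\epsilon},Y_{0}).$$
Let $\psi$ be a standard cutoff function of $\epsilon^{1/2}r$, equal to $1$ for $r\leq\epsilon^{-1/2}$ and to $0$ for $r\geq2\epsilon^{-1/2}$. Put
$$(\tilde{A},\tilde{g},\tilde{Y})=\psi\,(A_{\epsilon},g_{\epsilon},Y)+(1-\psi)\,(\cos(\epsilon r),g^{\rm out}_{\epsilon},Y_{0}).$$
These data are $G_{0}$-invariant. Hence $\mathcal{G}(\tilde{A},\epsilon^{2}\tilde{g},\tilde{Y})$ descends to $N_{k}$. Together with the round metric, it defines a smooth $\Z_{m}$-invariant metric $\mathcal{G}_{\epsilon}$ on $\widetilde{M}_{k}$.

By Proposition \ref{Tube}, it remains to estimate the Ricci tensor on the annulus $\epsilon^{-1/2}\leq r\leq2\epsilon^{-1/2}$. There, (\ref{ALE}), (\ref{Y}), (\ref{Phi}), (\ref{Outer}) and (\ref{h}) give
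\begin{align*}
\tilde{g}-g^{\rm out}_{\epsilon}&=O(r^{-4}+\epsilon^{2}r^{-1/2}+\epsilon^{4}r^{4})=O(\epsilon^{2}),\\
\tilde{A}-\cos(\epsilon r)&=O(\epsilon^{2}r^{-3/2}+\epsilon^{4}r^{4})=O(\epsilon^{2}),\\
\tilde{Y}-Y_{0}&=O(r^{-3/2}).
\end{align*}
Each derivative improves these bounds by a factor $r^{-1}\leq\epsilon^{1/2}$. Since $Y_{0}$ is a Killing field of $g^{\rm out}_{\epsilon}$, we have
$$\epsilon^{-2}\,\II=O(r^{-5/2}+\epsilon^{2})=O(\epsilon^{5/4}).$$

We compare (\ref{ADM}) for $\mathcal{G}_{\epsilon}$ and for $\mathcal{G}^{\rm out}$, measuring with respect to $\mathcal{G}_{\epsilon}$. The terms involving $\Ric_{\mathbf{g}}$, $\Delta A$ and $\nabla^{2}A$ differ by $O(\epsilon^{-2}r^{-2}\epsilon^{2})=O(\epsilon)$. The terms involving $\II$ in the first and third lines are $O(\epsilon^{5/4})$. The second line is $O(\epsilon^{-1}r^{-1}\epsilon^{5/4})=O(\epsilon^{3/4})$. Since $\mathcal{G}^{\rm out}$ has Einstein constant $4$, we conclude that on all of $\widetilde{M}_{k}$,
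$$|\Ric_{\mathcal{G}_{\epsilon}}-4\mathcal{G}_{\epsilon}|\leq\frac{\eta}{2}+C\epsilon^{1/2}.$$

The tube $\{r\leq2\epsilon^{-1/2}\}$ has volume $O(\epsilon^{2})$, and its complement is isometric to $\{t>2\epsilon^{1/2}\}\subset Q$. Since $\vol(Q)=\pi^{3}/m$, the quotient metric on $M_{k}$ has volume $\pi^{3}/m^{2}+O(\epsilon^{2})$. For small $\epsilon$ it has all the required properties.
\end{proof}

\section{The homotopy type and the $\rho$-invariant}

\noindent In this section, we identify $M_{k}$ and complete the proofs of the main theorems. We assume that $k\equiv1\pmod m$.

\begin{lem}\label{Identification}
There is a $\Z_{m}$-equivariant homeomorphism $\widetilde{M}_{k}\rightarrow\Sigma_{k}$.
\end{lem}
\begin{proof}
Both spaces carry a circle action commuting with $\Z_{m}$. On $\widetilde{M}_{k}$ it is the Gibbons--Hawking circle in $G_{0}$, and on $\Sigma_{k}$ it is $(e^{is}x,e^{-is}y,u,w)$. Both actions are free away from their fixed sets. We first compare the orbit spaces.

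Put $\mu=\frac{1}{2}(|x|^{2/m}-|y|^{2/m})$. The map $(x,y)\mapsto(xy,\mu)$ identifies $\C^{2}/S^{1}$ with $\C\times\R$. Thus $(u,\mu,w)$ identifies the orbit space of the variety $xy=u^{m}-w^{k}$ with $\C\times\R\times\C$. Dividing by the weighted scaling of this variety, we find that $\Sigma_{k}/S^{1}$ is the unit sphere $S^{4}$ in these coordinates. The generator $\gamma$ acts by $u\mapsto\xi u$. The image of the fixed set is the torus knot
$$\Lambda=\{\mu=0,\ u^{m}=w^{k}\}\subset S^{4},$$
which is connected because $m$ and $k$ are coprime.

By (\ref{Moment}), $R_{\kappa z}$ turns $p$ through the angle $kz/m$ about the $p_{3}$-axis. So the functions $z$ and
$$p'=(e^{ikz/m}(p_{1}+ip_{2}),p_{3})$$
identify $N_{k}/S^{1}$ with $S^{1}\times\R^{3}$, compatibly with (\ref{Gluing}). The image of the fixed set is $\{p'_{3}=0,\ (p'_{1}+ip'_{2})^{m}=e^{ikz}\}$. The other piece of $\widetilde{M}_{k}$ has orbit space $D^{2}\times S^{2}$. We map the union to $S^{4}$ by letting $(u,\mu)$ have the direction of $p'$, letting $w$ have argument $z$, and reparametrizing the radial variable. For a suitable reparametrization, this is a $\Z_{m}$-equivariant homeomorphism $\widetilde{M}_{k}/S^{1}\rightarrow S^{4}$ which takes the image of the fixed set to $\Lambda$.

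We now have two $\Z_{m}$-equivariant principal circle bundles over $Z=S^{4}\setminus\Lambda$. Such bundles are classified by their Chern classes in $H^{2}_{\Z_{m}}(Z;\Z)$ \cite{HY76}. Their restrictions to the sphere $Z_{0}=\{w=0\}$ are isomorphic. Indeed, both are the link $L$, via
$$(x,y,u)=(\zeta_{1}^{m},\zeta_{2}^{m},\zeta_{1}\zeta_{2}),$$
and this substitution turns the action in Lemma \ref{Free} into (\ref{Action}).

By Alexander duality, $H^{1}(Z;\Z)=0$ and $H^{2}(Z;\Z)=\Z$. So there is an exact sequence
$$0\rightarrow H^{2}(B\Z_{m};\Z)\rightarrow H^{2}_{\Z_{m}}(Z;\Z)\rightarrow H^{2}(Z;\Z),$$
and likewise for $Z_{0}$. The restriction $H^{2}(Z;\Z)\rightarrow H^{2}(Z_{0};\Z)$ is injective, because $Z_{0}$ and $\Lambda$ have linking number $\pm m$. Hence the restriction is injective on equivariant cohomology as well, and the two bundles over $Z$ are isomorphic. The fibers over $\Lambda$ are single points, so the isomorphism extends to a homeomorphism.
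\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2} (2)]
By Lemma \ref{Identification}, $M_{k}$ is homeomorphic to $\Sigma_{k}/\Z_{m}$. Since $m$ and $k$ are coprime, $\Sigma_{k}$ is a homotopy sphere \cite{Mil68}. The map
$$\Sigma_{k}\rightarrow S^{5},\qquad(x,y,u,w)\mapsto\frac{(x,\bar{y},u)}{|(x,\bar{y},u)|},$$
is equivariant for the scalar action of $\Z_{m}$ on $S^{5}$. With suitable orientations it has degree $k$. By modifying it on a free orbit of discs, we can change the degree by any multiple of $m$. As $k\equiv1\pmod m$, we obtain an equivariant map of degree one. It descends to a homotopy equivalence $\Sigma_{k}/\Z_{m}\rightarrow L^{5}_{m}$.
\end{proof}

Let $\Z_{m}$ act freely on a closed oriented odd-dimensional manifold $\Sigma$, preserving the orientation. Suppose that $\Sigma$ is the boundary of a compact oriented $\Z_{m}$-manifold $B$. For $\gamma'\neq1$ in $\Z_{m}$, the $\rho$-invariant is
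$$\rho(\gamma',\Sigma)=L(\gamma',B)-\Sign(\gamma',B).$$
Here $\Sign$ is the equivariant signature, and $L(\gamma',B)$ is the sum of the fixed point contributions in the $G$-signature formula. The difference does not depend on $B$ \cite[\S7]{AS68}. It is moreover invariant under equivariant orientation preserving homeomorphisms \cite[\S\S14B, 14E]{Wal99}; see also \cite[\S3]{MW08}. In particular,
$$\|\rho\|(\Sigma/\Z_{m})=\max_{\gamma'\neq1}|\rho(\gamma',\Sigma)|$$
is a homeomorphism invariant of the quotient when $\Sigma$ is simply connected.

\begin{proof}[Proof of Theorem \ref{Main2} (3)]
For small $c\neq0$, let $B$ be the Milnor fiber
$$B=\{xy=u^{m}-w^{k}+c\}\cap\{|x|^{2}+|y|^{2}+|u|^{2}+|w|^{2}\leq1\}.$$
It is invariant under (\ref{Action}), and its boundary is equivariantly diffeomorphic to $\Sigma_{k}$. Its third Betti number is $(m-1)(k-1)$ \cite{Mil68}. Hence
$$|\Sign(\gamma,B)|\leq(m-1)(k-1).$$

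The fixed points of $\gamma$ in $B$ are the $k$ points with $x=y=u=0$ and $w^{k}=c$. At each of them, $\gamma$ acts on the complex tangent space with eigenvalues $\xi,\xi^{-1},\xi$. So all $k$ contributions to $L(\gamma,B)$ are equal, and each has absolute value
$$\Big|\frac{\xi+1}{\xi-1}\Big|^{3}=\cot^{3}\frac{\pi}{m}.$$
The function $m^{-1}\cot(\pi/m)$ is increasing in $m$, and $\cot(\pi/7)>2$. Thus $\cot^{3}(\pi/m)\geq(2m/7)^{3}\geq m$ for $m\geq7$. It follows that
$$|\rho(\gamma,\Sigma_{k})|\geq km-(m-1)(k-1)\geq k.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
By Theorem \ref{Main2}, each $M_{k}$ is homotopy equivalent to $L^{5}_{m}$ and admits the required metrics. Also $\|\rho\|(M_{k})\geq k$. Choose a sequence of values of $k$ along which $\|\rho\|(M_{k})$ is strictly increasing. The corresponding manifolds are pairwise non-homeomorphic.
\end{proof}

We close with the extension to higher dimensions.

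\begin{cor}\label{Products}
Let $n\geq5$ and $n\equiv1\pmod 4$. There are $v,D>0$ such that $\mathcal{M}(n,v,D)$ contains infinitely many homotopy equivalent, pairwise non-homeomorphic manifolds. Their metrics can be chosen with Ricci curvature arbitrarily close to a fixed positive constant.
\end{cor}
\begin{proof}
Write $n=5+4l$. Consider $M_{k}\times\C P^{2l}$, where the Fubini--Study metric is scaled to have Einstein constant $4$. These products are homotopy equivalent. After a fixed rescaling, they satisfy the required bounds by Theorem \ref{Main2} and Myers' theorem. Replacing $B$ by $B\times\C P^{2l}$ multiplies both $L(\gamma,B)$ and $\Sign(\gamma,B)$ by the signature of $\C P^{2l}$, which is $1$. Hence $\|\rho\|(M_{k}\times\C P^{2l})\geq k$, and we conclude as above.
\end{proof}

\end{document}
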